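\documentclass[11pt]{article}
\usepackage{a4,amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\theenumi}{(\alph{enumi})}
\renewcommand{\labelenumi}{\theenumi}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
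\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\Fm}{\mathfrak{m}}
\newcommand{\Fp}{\mathfrak{p}}
\newcommand{\Fq}{\mathfrak{q}}
\newcommand{\dbl}{[\![}
\newcommand{\dbr}{]\!]}
\newcommand{\dpl}{(\!(}
\newcommand{\dpr}{)\!)}
\newcommand{\ulD}{\underline{D}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\alg}{\mathrm{alg}}

\begin{document}

\title{Weak Admissibility in Equal Characteristic\\ over Arbitrary Complete Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be any complete extension of $\BF_q\dpl\zeta\dpr$. We classify the local shtukas over $\CO_K$ up to isogeny by those $z$-isocrystals over $\CO_K/\zeta$ with Hodge-Pink structure which satisfy the inequality of weak admissibility on the Frobenius eigenvectors of their tensor powers. This analog of the Colmez-Fontaine Theorem needs no hypothesis on $K$, no section of the residue field, and no rigidification. We then determine exactly the fields over which weak admissibility in the usual sense suffices. Their class is strictly larger than the one in Hartl's theorem, and strictly smaller than the class of fields without perfectoid subfield. Finally we show that the Tate module of local shtukas is fully faithful if and only if some $p$-power root of $\zeta$ is missing from $K$.
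\end{abstract}

\tableofcontents

\subsection*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Colmez and Fontaine~\cite{CF} characterized the filtered isocrystals of crystalline Galois representations by a numerical condition, weak admissibility. In equal characteristic the coefficient field is $E=\BF_q\dpl z\dpr$, the base field is a complete extension $K$ of $\BF_q\dpl\zeta\dpr$ with residue field $k$, filtrations give way to the lattices of Pink~\cite{Pink}, and crystalline representations to local shtukas over $\CO_K$. Genestier and Lafforgue~\cite{GL} proved ``weakly admissible implies admissible'' in this setting when $K$ is discretely valued and $k$ is perfect. Hartl~\cite[Theorem 2.5.3]{Hartl}, adapting the methods of Berger~\cite{Berger} and Kisin~\cite{Kisin}, proved it for every $K$ with a fixed section $k\hookrightarrow\CO_K$ such that
\begin{itemize}
\item[(H)] the completed compositum $\widetilde K$ of $k^\alg$ and $K$ contains no perfectoid field.
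\end{itemize}
Here a complete field $K$ of characteristic $p$ contains a perfectoid field precisely when $K^\flat:=\bigcap_mK^{p^m}$ is non-trivially valued.

To our knowledge this is still the most general form of the theorem in equal characteristic; for later developments of the theory see \cite{HK,HV,CH}. In mixed characteristic a complementary question has been answered, namely for which isocrystals and Hodge types the implication holds over all fields at once \cite{HartlRZ,CFS,Chen,Shen,Wu}. Hartl's theorem has two limitations. It excludes many fields. And it classifies only \emph{rigidified} local shtukas, which by Proposition~\ref{PropNonRigid} leaves out some local shtukas over every field satisfying (H) that is not discretely valued.

In this article we remove both limitations. To this end we reduce a local shtuka modulo $\zeta$ and not modulo the maximal ideal, as is done for $p$-divisible groups over algebraically closed fields in \cite{FF,SW}. Put $S=\CO_K/\zeta$.

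\bigskip\noindent
{\bf Definition.} A \emph{$z$-isocrystal over $S$} is a finite free $S\dpl z\dpr$-module $D$ with an isomorphism $F:\sigma^*D\to D$. It has a canonical lift to the punctured open unit disc, whose completion at $z=\zeta$ is a $K\dbl z-\zeta\dbr$-module $\Fp$. A \emph{Hodge-Pink structure} on $D$ is a lattice $\Fq\subset\Fp[\frac1{z-\zeta}]$.

\bigskip
Every local shtuka $M$ gives such a pair $\BH(M)=\ulD=(D,\Fq)$, and the pairs isomorphic to some $\BH(M)$ are called \emph{admissible}. The functor $\BH$ is fully faithful on the isogeny category (Theorem~\ref{ThmH}). Let $\breve K$ be the completed maximal unramified extension of $K$, and let $\breve D$ be the base change of $D$ to $\CO_{\breve K}/\zeta$. An \emph{eigenvector} is an element $x\ne0$ with $Fx=z^dx$ for some $d\in\BZ$. We put $t_N(x)=d$, and we let $t_H(x)$ be the largest $h$ such that the canonical lift of $x$ lies in $(z-\zeta)^h\Fq$. Our first main result holds for every $K$.

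\bigskip\noindent
{\bf Theorem~\ref{ThmAll}.} {\it The pair $\ulD$ is admissible if and only if $t_H(\ulD)=t_N(\ulD)$ and $t_H(x)\le t_N(x)$ for all eigenvectors $x$ of all tensor powers of $\breve D$. It suffices to test the eigenvectors of $(\wedge^r\breve D)^{\otimes2}$ for $0<r<\operatorname{rk}D$.}

\bigskip
For algebraically closed $K$ this restates \cite[Theorem 2.4.7]{Hartl} by means of the classification of Hartl and Pink~\cite{HP}. The point is that for general $K$ an unramified extension already produces enough eigenvectors.

This numerical condition is stronger than weak admissibility in the usual sense, which tests only the $F$-stable direct summands of $D$. A strengthening cannot be avoided, and even the tensor square is needed (Example~\ref{ExSquare}). Our second main result says exactly when the usual condition is enough. Let $\CK$ be the field of $\sigma$-invariant meromorphic functions on the punctured open unit disc over $\breve K$. One may think of it as the function field of the Hartl-Pink curve of $\breve K^\flat$. The group $\Gamma=\Gal(k^\sep/k)$ acts on it, and we ask that the curve carry no Galois stable linear system:
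\begin{itemize}
\item[(L)] every finite dimensional $E$-subspace $W\subset\CK$ such that each $\gamma(W)$, $\gamma\in\Gamma$, is of the form $c_\gamma W$ with $c_\gamma\in\CK^\times$ has dimension at most one.
\end{itemize}

\noindent
{\bf Theorem~\ref{ThmExact}.} {\it Weakly admissible implies admissible over $K$ if and only if $K$ satisfies {\rm(L)}. If a section $k\hookrightarrow\CO_K$ is fixed, the same is true for $z$-isocrystals over $k$ with the definitions of \cite{Hartl}.}

\bigskip
One might hope to replace (L) by (H), which is described as minimal in \cite[\S2.3]{Hartl}, or by one of the conditions
\begin{itemize}
\item[(U)] $\breve K$ contains no perfectoid field,
\item[(P)] $K$ contains no perfectoid field.
\end{itemize}
This is impossible in general.

\bigskip\noindent
{\bf Theorem~\ref{ThmCompare}.} {\it For fields with a section we have $\rm(H)\Rightarrow(U)\Rightarrow(L)\Rightarrow(P)$. The four conditions are equivalent if $k$ is perfect. In general none of the three implications can be reversed.}

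\bigskip
Finally we settle, for valuation rings, the question left open in \cite[\S2.1]{Hartl} of when a local shtuka can be recovered from its Galois representation. The discretely valued case is due to Anderson~\cite{Anderson} and Kim~\cite{Kim}.

\bigskip\noindent
{\bf Theorem~\ref{ThmTate}.} {\it The Tate module functor on local shtukas over $\CO_K$ is fully faithful if and only if $\zeta\notin K^\flat$.}

\bigskip
Our proofs use Hartl's Slope Filtration Theorem to produce a destabilizing submodule. The main new step, carried out in Chapter~\ref{Chapt1}, is that the determinant of such a submodule always descends to the perfect field $\breve K^\flat$. There it has an eigenvector, at the cost of at most one unit of degree. Chapter~\ref{Chapt2} derives the main theorems, and Chapter~\ref{Chapt3} contains the examples.

\section{Isocrystals Modulo \texorpdfstring{$\zeta$}{zeta}}\label{Chapt1}

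In this chapter we lift $z$-isocrystals from $\CO_K/\zeta$ to the punctured disc and study the submodules of rank one of the lift.

\subsection{Notation}

We use the following symbols.
\begin{tabbing}
$\CO_K,\ \Fm_K,\ k$\quad\=\kill
$E,\ E_s$\>the fields $\BF_q\dpl z\dpr$ and $\BF_{q^s}\dpl z\dpr$, of characteristic $p$,\\[1mm]
$K$\>an extension of $\BF_q\dpl\zeta\dpr$, complete for an absolute value with $0<|\zeta|<1$,\\[1mm]
$\CO_K,\ \Fm_K,\ k$\>its valuation ring, maximal ideal and residue field; $S=\CO_K/\zeta$,\\[1mm]
$K^\flat$\>the closed perfect subfield $\bigcap_mK^{p^m}$,\\[1mm]
$\breve K\subset\overline K$\>the completed maximal unramified extension and algebraic closure,\\[1mm]
$Y\supset Y'$\>the punctured discs $\{0<|z|<1\}$ and $\{0<|z|\le|\zeta|\}$ over $K$,\\[1mm]
$B$\>the ring of functions $\sum_{i\in\BZ}b_iz^i\in\CO(Y)$ with all $b_i\in\CO_K$,\\[1mm]
$t,\ t_-$\>the elements $z-\zeta$ and $\prod_{i\ge0}(1-\zeta^{q^i}/z)$ of $B$,\\[1mm]
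$\sigma$\>the map $f=\sum b_iz^i\mapsto f^\sigma=\sum b_i^qz^i$,\\[1mm]
$\|f\|_\rho$\>the norm $\max_i|b_i|\rho^i$.
\end{tabbing}
A breve denotes base change to $\breve K$. The group $\Gamma=\Gal(k^\sep/k)$ acts on $\breve K$, and Galois descent modulo the powers of $\zeta$ gives $\breve S^\Gamma=S$ and $\breve K^\Gamma=K$. We have $B/\zeta B=S\dpl z\dpr$, $\CO(Y)^\sigma=E$, $t_-\equiv1\bmod\zeta$ and $t_-=z^{-1}t\cdot t_-^\sigma$. The Laurent expansion of $t_-^{-1}$ on $|z|>|\zeta|$ has coefficients in $\CO_K$. Therefore
\begin{equation}\label{EqInt}
\text{an element of $B[t_-^{-1}]$ which is holomorphic on $|z|<1$ lies in $\CO_K\dbl z\dbr$.}
\end{equation}

\subsection{Results on \texorpdfstring{$\sigma$}{sigma}-Modules}

A \emph{$\sigma$-module} on $Y$ or $Y'$ is a vector bundle $\CN$ with an isomorphism $F:\sigma^*\CN\to\CN$. In the case of $Y'$ the isomorphism is given on $0<|z|\le|\zeta|^q$. We write $Fx$ for $F(\sigma^*x)$. A \emph{$\sigma$-line} in $\CN$ is a $\sigma$-submodule of rank one, not necessarily saturated. The \emph{degree} of $\CN$ is the integer $d$ such that $\det\CN|_{Y'}$ becomes isomorphic over $\overline K$ to $\CO(d)=(\CO,z^{-d}\sigma)$. A $\sigma$-module on $Y'$ is \emph{isoclinic of slope zero} if over $\overline K$ it is a direct sum of copies of $\CO(0)$. We collect what we need from \cite{Hartl}.

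\begin{theorem}\label{ThmCited}
\begin{enumerate}
\item {\rm\cite[1.5.8, 1.6.6, 1.7.6]{Hartl}} A $\sigma$-module on $Y'$ is isoclinic of slope zero if and only if it extends to a vector bundle on $|z|\le|\zeta|$ on which $F$ remains an isomorphism. In that case all its $\sigma$-submodules have degree $\le0$.
\item {\rm\cite[1.7.7]{Hartl}} A $\sigma$-module of degree zero on $Y'$ which is not isoclinic of slope zero has a saturated $\sigma$-submodule of positive degree.
\item {\rm\cite[1.3.5]{Hartl}} If $A\in\GL_n(K\langle z/\zeta^q\rangle)$, every solution of $x=Ax^\sigma$ in $\CO(Y')^n$ or in $K\dpl z\dpr^n$ lies in $K\langle z/\zeta\rangle[z^{-1}]^n$.
\item {\rm\cite[2.5.1]{Hartl}} If $\CN$ is a $\sigma$-module on $Y$, every saturated $\sigma$-submodule of $\CN|_{Y'}$ extends uniquely to a saturated $\sigma$-submodule of $\CN$.
\item {\rm\cite[A.6.2]{Hartl}} A vector bundle on $|z|\le1$ whose sections on $|z|=1$ are identified with $K\langle z,z^{-1}\rangle^n$ has a basis which is also a basis of $\CO_K\langle z,z^{-1}\rangle^n$.
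\item {\rm\cite[1.4.4, 1.4.5]{Hartl}} Over $\overline K$ the group $\Hom(\CO(d),\CO(d'))$ is zero for $d>d'$ and equals $E$ for $d=d'$. Two solutions of $f^\sigma=zf$ on $Y$ with a common zero are linearly dependent over $E$.
\end{enumerate}
\end{theorem}

In (e) we have applied the cited lemma to $\operatorname{Spf}\CO_K$, which has no non-trivial admissible blowing-ups. The resulting locally free $\CO_K\langle z\rangle$-module is free, because its reduction to $k[z]$ is. It follows from (a) that $(\CO,z^{-d}a\,\sigma)$ has degree $d$ whenever $a\in K\langle z/\zeta^q\rangle^\times$.

\begin{lemma}\label{LemmaInt}
Let $A\in M_n(B[t_-^{-1}])$ and $x\in\CO(Y)^n$ satisfy $x^\sigma=Ax$. Then $x\in B^n$. If $A\in M_n(B)$, it is enough to assume $x\in\CO(Y')^n$.
\end{lemma}

\begin{proof}
If $A\in M_n(B)$ and $x$ converges on $0<|z|\le\rho$, then so does $x^\sigma$. Hence $x$ converges on $0<|z|\le\rho^{1/q}$, and by iteration on $Y$. For the first assertion fix $|\zeta|<\rho<1$. The coefficients of $A$ on $|z|=\rho$ are integral, so $\|A^{\sigma^m}\|_\rho\le\|A\|_\rho$. From $x^{\sigma^m}=A^{\sigma^{m-1}}\cdots A\,x$ we get $|x_i|^{q^m}\rho^i\le\|A\|_\rho^m\|x\|_\rho$ for all $m$. This forces $|x_i|\le1$. (Compare \cite[2.3.7]{Hartl}.)
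\end{proof}

\subsection{Lifts and Slope Filtrations}

Every element of the maximal ideal of $S$ is nilpotent. So a series in $S\dpl z\dpr$ with non-zero image in $k\dpl z\dpr$ is the sum of a nilpotent Laurent polynomial and an element of $z^\BZ S\dbl z\dbr^\times$. In particular $S\dpl z\dpr$ is a local ring.

\begin{definition}
A \emph{$z$-isocrystal over $S$} is a finite free $S\dpl z\dpr$-module $D$ with a $\sigma$-linear endomorphism $F$ whose matrix is invertible. A \emph{sub-isocrystal} is an $F$-stable direct summand. We call $D$ \emph{pure} of slope $d/s$ if, after multiplying $d$ and $s$ by a positive integer, the matrix of $z^{-d}F^s$ in some basis lies in $\GL_n(S\dbl z\dbr)$.
\end{definition}

Sub-isocrystals and the quotients by them are again $z$-isocrystals. If $z^{-d}F^s$ has matrix $A$ in a basis $(e_i)$, it has matrix $A^{\sigma^m}$ in the basis $(F^me_i)$. By \emph{twisting the basis} in this way we can annihilate any finite set of nilpotent coefficients of $A$.

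The next lemma is Dwork's trick; compare \cite{GL} and \cite[2.3.1]{Hartl}.

\begin{lemma}\label{LemmaDwork}
Let $\Phi$ be a $\sigma^s$-linear endomorphism of a finite free $B$-module $N$. Then the map on invariants $N^\Phi\to(N/\zeta N)^\Phi$ is bijective.
\end{lemma}

\begin{proof}
If $A$ is the matrix of $\Phi$, then $\|\Phi^m(\zeta x)\|_\rho\le|\zeta|^{q^{sm}}\|A\|_\rho^m\|x\|_\rho$ for all $x\in N$ and $0<\rho<1$. Hence $\sum_m\Phi^m$ converges on $\zeta N$ to an inverse of $1-\Phi$.
\end{proof}

\begin{proposition}\label{PropLift}
Reduction modulo $\zeta$ is a tensor equivalence from finite free $B$-modules with a $\sigma$-linear $F$ of invertible matrix to $z$-isocrystals over $S$. The lift $\cD$ of $D$ has a basis in which the matrix of $F$ lies in $\GL_n(\CO_K\dbl z\dbr[z^{-1}])$. A sub-isocrystal $D'$ lifts to a direct summand of $\cD$ whose quotient lifts $D/D'$. The same holds with $\sigma^s$ in place of $\sigma$.
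\end{proposition}

\begin{proof}
Full faithfulness is Lemma~\ref{LemmaDwork} for the internal Hom. Let $b$ be the matrix of $F$ on $D$. After twisting the basis, $\det b\in z^\BZ S\dbl z\dbr^\times$. Since $S\dpl z\dpr$ is local, $b$ is the product of $\operatorname{diag}(\det b,1,\dots,1)$ and elementary matrices. Each factor lifts to $\GL_n(\CO_K\dbl z\dbr[z^{-1}])$. Given $D'$, write $b$ in block triangular form, lift the diagonal blocks in this way, and lift the remaining block arbitrarily.
\end{proof}

From now on $\cD$ denotes the lift of $D$, and $\CP=\cD\otimes_B\CO_Y$ the associated $\sigma$-module on $Y$. By Lemma~\ref{LemmaInt} the functor $D\mapsto\CP$ is fully faithful.

\begin{proposition}\label{PropSlope}
\begin{enumerate}
\item Every $z$-isocrystal $D$ over $S$ has a filtration by sub-isocrystals with pure graded pieces. Their slopes are the slopes of $D\otimes k\dpl z\dpr$.
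\item Let $D$ be pure, and let $\Phi=z^{-d}F^s$ have a matrix in $\GL_n(S\dbl z\dbr)$. Then $V=\breve\cD^\Phi$ is an $E_s$-vector space, stable under $F$ and $\Gamma$, and $\breve\cD=V\otimes_{E_s}\breve B$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $d/s$ be the least slope of $D\otimes k\dpl z\dpr$ and put $\Phi=z^{-d}F^s$. Multiplying $d$ and $s$ by an integer, we may assume that the non-zero slopes of $\Phi$ are $\ge1$. By \cite[1.5.9 and 1.5.10]{Hartl} the part of slope $d/s$ is a subobject of $D\otimes k\dpl z\dpr$ with a $\Phi$-stable lattice, and the quotient has a $z^{-1}\Phi$-stable lattice. After rescaling the latter, we obtain a basis in which $\Phi$ is integral and block triangular, with first diagonal block invertible over $k\dbl z\dbr$ and second diagonal block divisible by $z$. We lift this basis to $D$ and twist it. Then $\Phi$ has a matrix
\[
\begin{pmatrix}P&Q\\ zR&zN\end{pmatrix}
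\]
where $P,Q,R,N$ and $P^{-1}$ have entries in $S\dbl z\dbr$. The map $X\mapsto z(R+NX^{\sigma^s})(P+QX^{\sigma^s})^{-1}$ is a $z$-adic contraction on matrices with entries in $zS\dbl z\dbr$. Let $X$ be its fixed point. The columns of $\binom1X$ span a $\Phi$-stable direct summand $D_1$, on which $\Phi$ has the invertible integral matrix $P_1=P+QX^{\sigma^s}$. On $D/D_1$ it has the matrix $N_1=zN-XQ\equiv0\bmod z$. The matrix $Z$ of $D_1\xrightarrow{F}D\to D/D_1$ satisfies $ZP_1^\sigma=N_1Z^{\sigma^s}$, and comparing $z$-adic orders gives $Z=0$. So $D_1$ is a pure sub-isocrystal, and we conclude by induction. (Compare Zink~\cite{Zink} for $p$-divisible groups.)

(b) By Lang's theorem $D\otimes k^\sep\dpl z\dpr$ has a $\Phi$-invariant basis inside the given lattice. The equation $\Phi x=x$ on the lattice is finite \'etale modulo each power of $z$, and $\breve S$ is strictly henselian. So this basis lifts to a $\Phi$-invariant basis of $\breve D$, and then of $\breve\cD$ by Proposition~\ref{PropLift}. Finally $\breve B^{\sigma^s}=E_s$, and $F$ and $\Gamma$ commute with $\Phi$.
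\end{proof}

\subsection{Descent of \texorpdfstring{$\sigma$}{sigma}-Lines}

Let $\CL\subset\CO_Y^n$ be an invertible subsheaf with non-zero first projection. This projection identifies $\CL$ with the ideal sheaf of an effective divisor. For $\rho\in|\zeta|^{\BQ_{>0}}$ form the product $\prod(1-\alpha/z)$ over the geometric points $\alpha$ of the divisor with $|\alpha|\le\rho$, counted with multiplicity. It has coefficients in $K$, and it converges because the $\alpha$ are finite in number or tend to zero. So on $0<|z|\le\rho$ the sheaf $\CL$ has a unique generator $v_\rho$ whose first coordinate is this product. We call it the \emph{normalized generator}.

\begin{lemma}\label{LemmaDescent}
Assume that $(\sigma^s)^*\CL=\CL$ inside $\CO_Y^n$. Then all $v_\rho$ have coefficients in $K^\flat$. If $K^\flat$ is trivially valued, $\CL$ is generated by a vector in $E_s^n$ with first coordinate $1$.
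\end{lemma}

\begin{proof}
By uniqueness $v_\rho=(v_{\rho'})^{\sigma^{sm}}$ for $\rho'=\rho^{1/q^{sm}}$ and all $m$. This proves the first assertion. The non-constant coefficients of $\prod(1-\alpha/z)$ have absolute value $<1$. If $K^\flat$ is trivially valued they vanish. Then $v_\rho$ is independent of $\rho$, and hence fixed by $\sigma^s$.
\end{proof}

In the next proof we split a series according to the size of its coefficients, a device taken from \cite{HP} and \cite[\S6.2]{KL}.

\begin{lemma}\label{LemmaSection}
Assume that $K^\flat$ is non-trivially valued, and let $a=\sum a_iz^i\in K\langle z/\zeta^q\rangle^\times$ have coefficients in $K^\flat$. Then $af^\sigma=zf$ has a non-zero solution $f\in\CO(Y')$.
\end{lemma}

\begin{proof}
Put $\tau=|\zeta|^q$ and $\|\cdot\|=\|\cdot\|_\tau$. Let $\CA$ be the space of Laurent series over $K^\flat$ converging on $|z|=\tau$. Let $\CA'=\{f\in\CA:f^\sigma\in\CA\}$ be the subspace of those converging on $\tau\le|z|\le|\zeta|$. Consider the additive map $T:\CA'\to\CA$, $f\mapsto z^{-1}af^\sigma$. The group $\CA'$ is complete for $\max(\|f\|,\|Tf\|)$. The value group of $K^\flat$ is dense, so there is $u\in K^\flat$ such that $\kappa=|a_0u^{q-1}|$ satisfies $\tau^q<\kappa<\tau$. Then $\varepsilon=\max(\kappa/\tau,\tau\kappa^{-1/q})<1$. For $g\in\CA$ we have two estimates.
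\begin{itemize}
\item If all coefficients of $g$ have absolute value $\le|u|$, then $g\in\CA'$ and
\[\|Tg\|\le\tau^{-1}|a_0|\,|u|^{q-1}\|g\|\le\varepsilon\|g\|.\]
\item If all non-zero coefficients of $g$ have absolute value $\ge|u|$, then $Ug:=z\,\sigma^{-1}(a^{-1})\,\sigma^{-1}(g)$ lies in $\CA'$, satisfies $TUg=g$, and
\[\|Ug\|\le\tau|a_0|^{-1/q}|u|^{1/q-1}\|g\|\le\varepsilon\|g\|.\]
\end{itemize}
Distribute the terms of an arbitrary $g$ as $g=g'+g''$, with $g'$ of the first kind and $g''$ of the second. Then $(1-T)(g'-Ug'')=g-(Tg'+Ug'')$. The error has norm $\le\varepsilon\|g\|$, while $g'-Ug''$ and its image under $T$ have norm $\le\|g\|$. By iteration, $g=(1-T)h$ for some $h\in\CA'$ with $\|h\|\le\|g\|$.

The constant $u$ is of both kinds, so $g=(1-T)(u+Uu)=Uu-Tu$ has norm $\le\varepsilon|u|$. With $h$ as above, $f=u+Uu-h$ satisfies $Tf=f$ and $\|f\|=|u|\neq0$. The equation $f=z^{-1}af^\sigma$ extends the convergence of $f$ step by step to $Y'$.
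\end{proof}

\begin{proposition}\label{PropEigen}
Assume $K=\breve K$. Let $D$ be a $z$-isocrystal over $S$ and $\CL\subset\CP$ a $\sigma$-line on $Y$. Then there is a non-zero $x\in\cD\cap\CL(Y')$ with $Fx=z^dx$ and $d\le1-\deg\CL$.
\end{proposition}

\begin{proof}
Put $\delta=\deg\CL$. The sheaf $\CL$ injects into one of the graded pieces of the filtration of $\CP$ from Proposition~\ref{PropSlope}(a). Trivialize this piece by a basis of the space $V$ of Proposition~\ref{PropSlope}(b), ordered so that the first projection of $\CL$ is non-zero. In this basis $F$ has a matrix with entries in $E_s$, and $F^s$ is a power of $z$ times $\sigma^s$. So Lemma~\ref{LemmaDescent} applies to the image of $\CL$. Let $v=v_{|\zeta|}$ be its normalized generator.

We have $Fv=cv$ for a unit $c$ on $0<|z|\le|\zeta|^q$. The Newton polygon of $c$ shows that $c=z^{-\delta}a$ with $a\in K\langle z/\zeta^q\rangle^\times$. Moreover $c$ is the quotient of the first coordinates of $Fv$ and $v$, and both have coefficients in $K^\flat$. Expanding the quotient on a circle where the denominator has no zero, we see that $a$ has coefficients in $K^\flat$.

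If $K^\flat$ is non-trivially valued, take $x=fv$ with $f$ from Lemma~\ref{LemmaSection}. Then $Fx=z^{1-\delta}x$. Otherwise $v$ has entries in $E_s$ and $a\in\BF_{q^s}\dbl z\dbr^\times$. Then $af^\sigma=f$ for some $f\in\BF_q^\alg\dbl z\dbr^\times$, and $x=fv$ satisfies $Fx=z^{-\delta}x$. In both cases we view $x$ as a section of $\CL\subset\CP$ over $Y'$. It lies in $\cD$ by Lemma~\ref{LemmaInt}.
\end{proof}

\section{Hodge-Pink Theory over Arbitrary Fields}\label{Chapt2}

We first define the functor $\BH$ on all local shtukas and describe its image by $\sigma$-modules. We then turn this description into numerical criteria.

\subsection{The Functor \texorpdfstring{$\BH$}{H}}

\begin{definition}
Let $D$ be a $z$-isocrystal of rank $n$ over $S$ and put $\Fp=\cD\otimes_BK\dbl t\dbr$. A \emph{Hodge-Pink structure} on $D$ is a $K\dbl t\dbr$-lattice $\Fq\subset\Fp[t^{-1}]$. Morphisms of pairs $\ulD=(D,\Fq)$ are morphisms of $z$-isocrystals whose lifts respect the lattices. We let $t_N(\ulD)$ be the $z$-adic order of $\det F$ on $D\otimes k\dpl z\dpr$, and define $t_H(\ulD)$ by $\wedge^n\Fq=t^{-t_H(\ulD)}\wedge^n\Fp$. A sub-isocrystal $D'$ is given the lattice $\Fq'=\Fq\cap\Fp'[t^{-1}]$. We call $\ulD$ \emph{weakly admissible} if $t_H(\ulD')\le t_N(\ulD')$ for all sub-isocrystals $D'$, with equality for $D'=D$.
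\end{definition}

Following \cite[2.4.2]{Hartl}, let $\CQ\subset\CP[t_-^{-1}]$ be the $\sigma$-module on $Y'$ which equals $\CP$ away from the points $\zeta^{q^i}$, $i\ge0$, and whose completion at $\zeta^{q^i}$ is $F^i((\sigma^i)^*\Fq)$. Its formation commutes with tensor operations and with extension of $K$.

\begin{lemma}\label{LemmaDegree}
\begin{enumerate}
\item If $\CL\subset\CP$ is a $\sigma$-line whose completion at $\zeta$ lies in $t^h\Fq$, then $t_-^{-h}\CL$ is a $\sigma$-line in $\CQ$ of degree $\deg\CL+h$.
\item We have $\deg\CQ=t_H(\ulD)-t_N(\ulD)$.
\item Every saturated $\sigma$-submodule $\CQ'\subset\CQ$ of rank $r$ equals $\CQ\cap\CP'[t_-^{-1}]$ for a saturated $\sigma$-submodule $\CP'\subset\CP$ on $Y$, and $\wedge^r\CQ'=t_-^{-h}\wedge^r\CP'$ for some $h\in\BZ$.
\end{enumerate}
\end{lemma}

\begin{proof}
The inclusion in (a) holds at $\zeta$, hence at all $\zeta^{q^i}$. Multiplying a generator by $t_-^{-h}$ multiplies $F$ by $z^{-h}t^h$, and $t$ is a unit in $K\langle z/\zeta^q\rangle$. This gives the degree. Part (b) follows from $\deg\CP=-t_N(\ulD)$ and $\wedge^n\CQ=t_-^{-t_H(\ulD)}\wedge^n\CP$. For (c) extend $\CP\cap\CQ'[t_-^{-1}]$ to $Y$ by Theorem~\ref{ThmCited}(d). The two determinants differ only at the $\zeta^{q^i}$, and by the same order at each of them.
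\end{proof}

A \emph{local shtuka} over $\CO_K$ is a finite free $\CO_K\dbl z\dbr$-module $M$ with an isomorphism $F:\sigma^*M[t^{-1}]\to M[t^{-1}]$. Then $D=M\otimes S\dpl z\dpr$ is a $z$-isocrystal. Put $N=\Hom_B(M\otimes B,\cD)$. For all large $e$ we have $FN\subset t^{-e}N$, and therefore $t_-^{-e}N$ is $F$-stable. By Lemma~\ref{LemmaDwork} the identity of $D$ lifts uniquely to an $F$-equivariant map
\[
\delta_M:\ M\otimes B[t_-^{-1}]\longrightarrow\cD[t_-^{-1}].
\]
The same argument gives a map in the opposite direction. By uniqueness $\delta_M$ is an isomorphism, functorial in $M$ and compatible with tensor products and duals. We set
\[
\BH(M)=\bigl(D,\ \delta_M(M\otimes K\dbl t\dbr)\bigr),
\]
and we call $\ulD$ \emph{admissible} if it is isomorphic to some $\BH(M)$.

\begin{theorem}\label{ThmH}
The functor $\BH$ is fully faithful on local shtukas up to isogeny. A pair $\ulD$ is admissible if and only if $\CQ$ is isoclinic of slope zero. Admissible pairs are weakly admissible.
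\end{theorem}

\begin{proof}
Let $\ulD=\BH(M)$. The Frobenius of $M$ is invertible on $|z|\le|\zeta|^q$. So $\delta_M$ identifies $M\otimes\CO_{Y'}$ with $\CQ$, and $\CQ$ is isoclinic of slope zero by Theorem~\ref{ThmCited}(a). Weak admissibility follows from this and Lemma~\ref{LemmaDegree}(b).

For full faithfulness, internal Hom's reduce us to showing that $\delta_M$ maps $M[z^{-1}]^F$ onto $\cD^F\cap\Fq$. It maps into this set, because $\cD[t_-^{-1}]^F=\cD^F$ by Lemma~\ref{LemmaDwork}. Conversely an element $x\in\cD^F\cap\Fq$ is a section of $\CQ$, so $\delta_M^{-1}x$ has no poles on $Y$. It is meromorphic at $0$ by Theorem~\ref{ThmCited}(c), and lies in $M[z^{-1}]$ by \eqref{EqInt}.

Now assume that $\CQ$ is isoclinic of slope zero. Write $\cD=B^n$ and $F=b\sigma$ with $b\in\GL_n(\CO_K\dbl z\dbr[z^{-1}])$. Extend $\CQ$ over $z=0$ by Theorem~\ref{ThmCited}(a). Glue it along $|z|=|\zeta|$ to the bundle $\CO^n$ on $|\zeta|\le|z|\le1$, modified at $\zeta$ by $\Fq$. Choose a basis of the resulting bundle as in Theorem~\ref{ThmCited}(e), and let $G$ be the matrix with these columns. For large $e$ the matrices $t_-^eG^{\pm1}$ are holomorphic on $0<|z|\le1$ and have integral coefficients. Hence $G$ and $A=G^{-1}bG^\sigma$ lie in $\GL_n(B[t_-^{-1}])$.

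On $|z|\le|\zeta|^q$ the matrix $A$ is holomorphic and invertible, by the choice of the extension. On $|\zeta|^q<|z|<1$ the same is true of $b$ and $G^\sigma$, and of $G$ away from $\zeta$. So \eqref{EqInt} gives $A\in\GL_n(\CO_K\dbl z\dbr[t^{-1}])$, and $M=(\CO_K\dbl z\dbr^n,A\sigma)$ is a local shtuka. Identify $M\otimes S\dpl z\dpr$ with $D$ by $G\bmod\zeta$. Then $\delta_M=G$ by uniqueness, and $G\cdot K\dbl t\dbr^n=\Fq$. Thus $\BH(M)\cong\ulD$. (Compare \cite[2.4.7--2.4.10]{Hartl} for the rigidified case.)
\end{proof}

\begin{remark}\label{RemHartl}
Suppose that a section $k\hookrightarrow\CO_K$ is fixed, and that $D=D_0\otimes S\dpl z\dpr$ for a $z$-isocrystal $D_0$ over $k$. We then call $D$ \emph{constant}. Its lift is $D_0\otimes B$, and $F:\sigma^*D_0\to D_0$ identifies the Hodge-Pink structures of \cite[2.2.1]{Hartl} with ours. A \emph{rigidification} of $M$ is an $F$-equivariant isomorphism $M\otimes B[t_-^{-1}]\to(M\otimes k\dpl z\dpr)\otimes B[t_-^{-1}]$ which is the identity modulo $\Fm_K$. It is the unique lift of its reduction modulo $\zeta$. Conversely, if $\BH(M)\cong\ulD$ with $D$ constant, then $\delta_M$ becomes a rigidification once $M\otimes k\dpl z\dpr$ is identified with $D_0$ by $\delta_M\bmod\Fm_K$. So for constant $D$ admissibility has the same meaning as in \cite[2.3.3]{Hartl}. Weak admissibility in \cite[2.2.4]{Hartl} tests only the constant sub-isocrystals.
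\end{remark}

\subsection{A Criterion for Admissibility}

An \emph{eigenvector} of $D$ is an element $x\neq0$ with $Fx=z^dx$ for some $d\in\BZ$. It need not span a direct summand. By Lemma~\ref{LemmaDwork} it has a unique lift to $\cD$ satisfying the same equation, which we also call $x$. We put $t_N(x)=d$ and $t_H(x)=\max\{h:x\in t^h\Fq\}$. Tensor and exterior powers of $\breve D$ carry the lattices induced by $\breve\Fq$.

\begin{theorem}\label{ThmAll}
Let $K$ be arbitrary, and let $\ulD$ have rank $n$. The following are equivalent:
\begin{enumerate}
\item $\ulD$ is admissible,
\item $t_H(\ulD)=t_N(\ulD)$, and $t_H(x)\le t_N(x)$ for all eigenvectors $x$ of $\breve D^{\otimes m}$ and all $m\ge1$,
\item $t_H(\ulD)=t_N(\ulD)$, and $t_H(x)\le t_N(x)$ for all eigenvectors $x$ of $(\wedge^r\breve D)^{\otimes2}$ and all $0<r<n$.
\end{enumerate}
Thus $\BH$ is a tensor equivalence between all local shtukas over $\CO_K$ up to isogeny and the pairs satisfying {\rm(b)}.
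\end{theorem}

\begin{proof}
Assume (a). By Theorem~\ref{ThmH} we have $t_H(\ulD)=t_N(\ulD)$, and $\breve\CQ^{\otimes m}$ is isoclinic of slope zero. An eigenvector $x$ spans a $\sigma$-line of degree $-t_N(x)$ in $\breve\CP^{\otimes m}$. Lemma~\ref{LemmaDegree}(a) turns it into a $\sigma$-line of degree $t_H(x)-t_N(x)$ in $\breve\CQ^{\otimes m}$. This degree is $\le0$ by Theorem~\ref{ThmCited}(a), which proves (b).

Antisymmetrization is an injective morphism $(\wedge^r\ulD)^{\otimes2}\to\ulD^{\otimes2r}$, also over $\breve K$. It preserves $t_N(x)$ and does not decrease $t_H(x)$. So (b) implies (c).

Assume (c), and suppose that $\ulD$ is not admissible. Then $\CQ$ has degree zero and is not isoclinic of slope zero. By Theorem~\ref{ThmCited}(b) it has a saturated $\sigma$-submodule $\CQ'$ of degree $\ge1$, whose rank $r$ satisfies $0<r<n$. By Lemma~\ref{LemmaDegree} we have $\wedge^r\CQ'=t_-^{-h}\CL$ for a $\sigma$-line $\CL\subset\wedge^r\CP$ on $Y$, with $\deg\CL+h\ge1$. Apply Proposition~\ref{PropEigen} to $\breve\CL^{\otimes2}\subset(\wedge^r\breve\CP)^{\otimes2}$. The element it provides is non-zero modulo $\zeta$ by Lemma~\ref{LemmaDwork}. So it is an eigenvector $x$, and
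\[
t_N(x)\ \le\ 1-2\deg\CL\ \le\ 2h-1\ <\ 2h\ \le\ t_H(x).
\]
This contradicts (c).
\end{proof}

\subsection{When Weakly Admissible Implies Admissible}

Let $\CM$ be the field of meromorphic functions on $\breve Y$ and put $\CK=\CM^\sigma$. An element of $\CK$ without poles lies in $E$. We call a finite dimensional $E_s$-subspace $W\subset\CM^{\sigma^s}$ \emph{projectively stable} if for every $\gamma\in\Gamma$ there is a $c_\gamma\in\CM^{\sigma^s}$ with $\gamma(W)=c_\gamma W$. Condition (L) says that for $s=1$ these spaces have dimension $\le1$.

For $u\in\overline K$ with $0<|u|<1$ put $f_u=\sum_{\nu\in\BZ}u^{q^\nu}z^{-\nu}$. It converges on $Y$ and satisfies $f_u^\sigma=zf_u$. For $a\in E^\times$ the constant coefficient of $af_u$ has absolute value $|u|^{q^j}$, where $j=\ord_za$. Hence
\begin{equation}\label{EqIndep}
\text{$f_u$ and $f_{u'}$ are linearly independent over $E$ if }\ \log|u'|/\log|u|\notin q^\BZ.
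\end{equation}

\begin{lemma}\label{LemmaL}
\begin{enumerate}
\item We have $\rm(U)\Rightarrow(L)\Rightarrow(P)$.
\item Under {\rm(L)}, every projectively stable $E_s$-subspace of $\CM^{\sigma^s}$ has dimension $\le1$, for all $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The polar divisor of an element of $\CK$ is $\sigma$-invariant. Under (U) it vanishes by Lemma~\ref{LemmaDescent} with $n=1$. So $\CK=E$ and (L) holds. If (P) fails, choose $u\in K^\flat$ with $0<|u|<1$. By \eqref{EqIndep} the elements $1$ and $f_{u^{q+1}}/f_u$ of $\CK^\Gamma$ span a space violating (L).

(b) Let $W_s$ be projectively stable. The $E_s$-span $W'$ of the products $w_0w_1^\sigma\cdots w_{s-1}^{\sigma^{s-1}}$ with $w_i\in W_s$ is $\sigma$-stable. By Galois descent, $W'=W\otimes_EE_s$ for $W=W'\cap\CK$. We have $\gamma(W')=c'_\gamma W'$ with $c'_\gamma=c_\gamma c_\gamma^\sigma\cdots c_\gamma^{\sigma^{s-1}}\in\CK$. So $W$ is projectively stable, and $\dim_{E_s}W_s\le\dim_EW\le1$.
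\end{proof}

\begin{proposition}\label{PropSub}
Assume {\rm(L)}, and let $D$ be a $z$-isocrystal over $S$.
\begin{enumerate}
\item Every $\sigma$-line $\CL\subset\CP$ comes from a sub-isocrystal of $D$.
\item Every saturated $\sigma$-submodule $\CP'\subset\CP$ comes from a sub-isocrystal of $D$.
\item A morphism of $z$-isocrystals over $S$ which vanishes over $k$ is zero.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Assume first that $D$ is pure, and choose a basis $(e_i)$ of the space $V$ of Proposition~\ref{PropSlope}(b). After reordering it, $\breve\CL$ is generically spanned by $e=\sum g_ie_i$ with $g_i\in\CM$ and $g_1=1$. Stability under $F^s$ gives $g_i\in\CM^{\sigma^s}$. Since $\CL$ is defined over $K$, we have $\sum\gamma(g_i)\gamma(e_i)=c_\gamma\sum g_ie_i$ for each $\gamma\in\Gamma$ and some $c_\gamma\in\CM^\times$. As $(\gamma e_i)$ is another basis of $V$, the $E_s$-span $W$ of the $g_i$ satisfies $\gamma(W)=c_\gamma W$. In particular $c_\gamma\in\gamma(W)\subset\CM^{\sigma^s}$. By Lemma~\ref{LemmaL}(b) we get $W=E_s$, that is, $e\in V$.

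The line $E_se=V\cap\CM e$ is stable under $F$ and $\Gamma$. So $e$ spans a $\Gamma$-stable sub-isocrystal of $\breve D$. In a basis of $D$, some coordinate of $e$ is a unit of the local ring $\breve S\dpl z\dpr$, and dividing by it gives a $\Gamma$-invariant generator. We obtain a sub-isocrystal $D'\subset D$ of rank one with $\CL\subset\CP'$. The divisor of this inclusion is $\sigma$-invariant and defined over $K$. It vanishes by (P) and Lemma~\ref{LemmaDescent}. Hence $\CL=\CP'$.

In general let $(D_j)$ be the filtration of Proposition~\ref{PropSlope}(a), and let $j$ be minimal with $\CL\subset\CP_j$. By the pure case, $\CL$ maps isomorphically onto the $\sigma$-module $\CP''$ of a sub-isocrystal $D''\subset D_j/D_{j-1}$. The inverse map $\CP''\to\CP_j$ comes from a morphism $D''\to D_j$, because $D\mapsto\CP$ is fully faithful. This morphism is a split injection of modules, since its composite with the projection to $D_j/D_{j-1}$ is one. Its image is the required sub-isocrystal.

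(b) Let $r$ be the rank of $\CP'$. By (a), $\wedge^r\CP'$ comes from a sub-isocrystal $D''\subset\wedge^rD$ of rank one. A generator of its lift satisfies the Pl\"ucker relations. So $D''=\wedge^rD'$ for a unique direct summand $D'\subset D$, which is $F$-stable by uniqueness. The subbundles $\cD'\otimes\CO_Y$ and $\CP'$ have the same $r$-th exterior power, so they are equal.

(c) By internal Hom's it suffices to show that a non-zero $x\in D^F$ is non-zero over $k$. By (a), $x$ defines an isomorphism from $\CO(0)$ to the $\sigma$-module of a sub-isocrystal $D'$. By full faithfulness $x$ generates $D'$.
\end{proof}

\begin{theorem}\label{ThmExact}
The following are equivalent:
\begin{enumerate}
\item $K$ satisfies {\rm(L)},
\item every weakly admissible pair $\ulD$ over $K$ is admissible, so that $\BH$ is a tensor equivalence between all local shtukas over $\CO_K$ up to isogeny and the weakly admissible pairs.
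\end{enumerate}
If a section $k\hookrightarrow\CO_K$ is fixed, they are also equivalent to:
\begin{enumerate}\setcounter{enumi}{2}
\item every $z$-isocrystal over $k$ with Hodge-Pink structure over $K$ which is weakly admissible in the sense of \cite{Hartl} is admissible in the sense of \cite{Hartl}.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (L), and suppose that $\ulD$ is weakly admissible but not admissible. Then $\CQ$ has a saturated $\sigma$-submodule $\CQ'$ of positive degree. By Lemma~\ref{LemmaDegree}(c) and Proposition~\ref{PropSub}(b) it is associated with a sub-isocrystal $D'$. So $t_H(\ulD')-t_N(\ulD')=\deg\CQ'>0$, a contradiction. This proves (b).

Next let $D$ be constant, and let $D'$ be a sub-isocrystal with reduction $D_0'\subset D_0$. The map $D'\to(D_0/D_0')\otimes S\dpl z\dpr$ is zero by Proposition~\ref{PropSub}(c). Comparing ranks shows that $D'$ is constant. So (c) follows from (b) and Remark~\ref{RemHartl}.

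Now assume that (L) fails. We construct a weakly admissible pair which is not admissible, and which is constant if a section is given. By Remark~\ref{RemHartl} it violates both (b) and (c).

\smallskip
1. \emph{A representation of $\Gamma$.} Let the entries of $w\in\CK^n$ be a basis of a projectively stable space, with $n\ge2$. If $g\in M_n(E)$ satisfies $gw=\lambda w$ with $\lambda\in\CK$, then $\lambda$ is integral over $E$. So it has no poles and lies in $E$, and $g$ is scalar. For each $\gamma$ there is a $g_\gamma\in\GL_n(E)$ with $g_\gamma\gamma(w)\in\CK^\times w$. It is unique up to a scalar by the preceding remark. Thus $\gamma\mapsto g_\gamma$ is a homomorphism $\Gamma\to\PGL_n(E)$.

This homomorphism is continuous. Indeed $\|\cdot\|_{|\zeta|}$ extends to an absolute value on $\CM$ which induces the $z$-adic topology on $E$, and $\gamma(w)\to w$ as $\gamma\to1$. Scale $g_\gamma$ into the compact set $M_n(\BF_q\dbl z\dbr)\smallsetminus zM_n(\BF_q\dbl z\dbr)$. Every cluster point $g$ for $\gamma\to1$ satisfies $gw\wedge w=0$, and so is a non-zero scalar.

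Hence $\Gamma$ acts continuously on $(E^n)^{\otimes n}\otimes\det^{-1}$. The vector $y=w^{\otimes n}$ spans a $\CK$-line stable under the diagonal action. Let $V$ be the smallest $E$-subspace with $y\in V\otimes_E\CK$. It is $\Gamma$-stable, it has dimension $N\ge2$, and $\varphi(y)\ne0$ for every non-zero $\varphi\in V^\vee$.

\smallskip
2. \emph{The isocrystal.} Choose a $\Gamma$-stable lattice in $V$. By \cite[4.1.1]{Katz} it is isomorphic to the module of solutions of $x=b_0x^\sigma$ in $k^\sep\dbl z\dbr^N$, for some $b_0\in\GL_N(k\dbl z\dbr)$. Lift $b_0$ to $b\in\GL_N(\CO_K\dbl z\dbr)$, using the section if there is one. Put $\cD=(B^N,b\sigma)$ and $D=\cD/\zeta\cD$. By Hensel's lemma $\breve\cD=V\otimes_E\breve B$, with $F=1\otimes\sigma$ and diagonal action of $\Gamma$.

Let $\CL\subset\breve\CP$ be the line subbundle generically spanned by $y$. It is a $\Gamma$-stable $\sigma$-line. Its completion at $\zeta$ is a direct summand of $\breve\Fp$. Normalizing a unit coordinate, we find a generator $\ell$ of it which lies in $\Fp$. The subspaces $\{\varphi\in V^\vee:\ord_t\varphi(\ell)>m\}$ decrease with $m$ and have intersection zero. So there is an $e\ge0$ with $\ord_t\varphi(\ell)\le e$ for all $\varphi\ne0$.

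\smallskip
3. \emph{The lattice.} Choose an integer $c>\max(e,-\deg\CL)$ and put
\[
\Fq\ =\ t^{-(N-1)c}K\dbl t\dbr\,\ell\ +\ t^c\Fp.
\]
Then $t_H(\ulD)=0=t_N(\ulD)$. By Lemma~\ref{LemmaDegree}(a), $\breve\CQ$ contains a $\sigma$-line of degree $\deg\CL+(N-1)c>0$. So $\ulD$ is not admissible.

Let $D'$ be a sub-isocrystal of rank $0<r<N$. All slopes of $D'$ and $D/D'$ are zero, so $t_N(\ulD')=0$. By Proposition~\ref{PropSlope} the dual of $\breve\cD/\breve\cD'$ has a non-zero $F^s$-invariant element for some $s$, and by Hilbert 90 a non-zero $F$-invariant one. This is a form $0\ne\varphi\in V^\vee$ vanishing on $\Fp'$. If $a\ell+t^cv\in\Fq'$ with $a\in K\dpl t\dpr$ and $v\in\Fp$, applying $\varphi$ gives $\ord_ta\ge c-e$. Since $\Fq'\cap t^c\Fp=t^c\Fp'$, the module $\Fq'/t^c\Fp'$ has length $\le e$. Hence $t_H(\ulD')\le e-rc<0$, and $\ulD$ is weakly admissible.
\end{proof}

\subsection{Galois Representations}

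The \emph{Tate module} of a local shtuka is $T_zM=(M\otimes K^\sep\dbl z\dbr)^F$. It defines a faithful tensor functor to representations of $\Gal(K^\sep/K)$ over $\BF_q\dbl z\dbr$; see \cite[2.1.8]{Hartl}.

\begin{theorem}\label{ThmTate}
The functor $T_z$ is fully faithful if and only if $\zeta\notin K^\flat$. If $\zeta\in K^\flat$, it is not full even up to isogeny.
\end{theorem}

\begin{proof}
By internal Hom's, fullness means that for every $A\in\GL_n(\CO_K\dbl z\dbr[t^{-1}])$ every solution $x\in K\dbl z\dbr^n$ of $x=Ax^\sigma$ is integral.

Assume $\zeta\notin K^\flat$. By Theorem~\ref{ThmCited}(c), $x$ converges on $|z|\le|\zeta|$. Choose $e_0$ such that $t^{e_0}A^{-1}$ is integral. The equation $x^\sigma=A^{-1}x$ shows by induction that $x\prod_{j=1}^i(z-\zeta^{1/q^j})^{e_0}$ converges on $|z|\le|\zeta|^{1/q^i}$. So $x$ is meromorphic on the open unit disc, with poles at most at the $\zeta^{1/q^j}$, $j\ge1$. As $A$ is invertible at these points, the order $e\ge0$ of the pole, computed over $\overline K$, is independent of $j$. The polar divisor is defined over $K$, so $(z-\zeta^{1/q^j})^e\in K[z]$ for all $j$. But the degrees $[K(\zeta^{1/q^j}):K]$ are unbounded. Hence $e=0$, and $x$ is integral by Lemma~\ref{LemmaInt}.

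Assume $\zeta\in K^\flat$, and put $\wp(y)=y-y^q$. Define units $c_j$ of $\CO_{K^\flat}$ by $c_0=1$ and
\[
c_j=c_{j-1}-\zeta^j\bigl(c_{j-1}\zeta^{-j}\bigr)^{1/q^j}.
\]
Then $|c_j-c_{j-1}|<|\zeta|^{j-1}$ and $c_j\zeta^{-j}\in\wp(K)$. The limit $c$ is a unit with $c\zeta^{-j}\in\wp(K)+\CO_K$ for all $j\ge1$. Since $c/t=-\sum_{j\ge0}c\zeta^{-j-1}z^j$, there is a $g\in K\dbl z\dbr$ with $a:=g-g^\sigma\in c/t+\CO_K\dbl z\dbr$. The series $g$ is not integral, because $a$ is not. Now $x=\binom g1$ solves $x=Ax^\sigma$ for $A=\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)$, and no $z^mx$ is integral.
\end{proof}

\begin{corollary}
Under {\rm(L)} the weakly admissible pairs are closed under tensor products and duals, and they form a category equivalent to a full subcategory of the $E$-linear representations of $\Gal(K^\sep/K)$. This applies whenever the value group of $K$ has no non-zero infinitely $p$-divisible element.
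\end{corollary}

\begin{proof}
Combine Theorems~\ref{ThmExact} and \ref{ThmTate} with Lemma~\ref{LemmaL}(a). The condition on the value group implies (U).
\end{proof}

\section{Examples}\label{Chapt3}

This chapter shows that non-constant isocrystals, condition (L), and the tensor square all serve a purpose.

\subsection{Local Shtukas without Rigidification}

The following extends \cite[Example 2.3.11]{Hartl}, which treats one particular field. Note that a field satisfying (H) is never perfect.

\begin{proposition}\label{PropNonRigid}
If $K$ is neither discretely valued nor perfect, there is a local shtuka of rank two over $\CO_K$ which has no rigidification, for any section $k\hookrightarrow\CO_K$.
\end{proposition}

\begin{proof}
Let $\varepsilon(a)$ be the distance from $a\in K$ to the proper closed subfield $K^q$. It takes values arbitrarily close to $1$ on $\Fm_K$. To see this, subtract from some $a\notin K^q$ an almost best approximation and scale by an element of $K^q$, whose value group is dense. So we can choose $a_i\in\Fm_K$ for $i\ge0$ with $\varepsilon(a_{i+1})^q>|a_i|$ and $\varepsilon(a_i)^{q^i}\to1$. Put $a=\sum a_iz^i$, and let $M$ have the matrix $\left(\begin{smallmatrix}1&a\\0&t\end{smallmatrix}\right)$.

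Suppose that $M$ has a rigidification. Reduce it modulo $\zeta$ and lift by Proposition~\ref{PropLift}. We get $C\in\GL_2(B)$, congruent to the identity modulo $\Fm_K$, with $C\left(\begin{smallmatrix}1&a\\0&z\end{smallmatrix}\right)=\left(\begin{smallmatrix}1&0\\0&z\end{smallmatrix}\right)C^\sigma$. Its upper left entry is $\sigma$-invariant, hence equal to $1$. Its upper right entry $v=\sum v_iz^i$ has $v_i\in\Fm_K$ and $v_{i-1}=v_i^q-a_i$ for $i\ge0$. Thus $|v_{i-1}|\ge\varepsilon(a_i)$ for all $i\ge0$. It follows that $|v_i|^q>|a_i|$, and so $|v_{i-1}|=|v_i|^q$. Then $|v_{-1}|=|v_{i-1}|^{q^i}\ge\varepsilon(a_i)^{q^i}\to1$, a contradiction.
\end{proof}

\subsection{Comparison of the Conditions on the Base Field}

\begin{theorem}\label{ThmCompare}
For fields with a section $k\hookrightarrow\CO_K$ we have $\rm(H)\Rightarrow(U)\Rightarrow(L)\Rightarrow(P)$. If $k$ is perfect, then $\rm(P)\Rightarrow(H)$. In general none of the three implications can be reversed.
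\end{theorem}

We need two lemmas.

\begin{lemma}\label{LemmaDense}
Let $\Omega$ be a complete valued field containing $k^\sep$ as a trivially valued subfield. Suppose the action of $\Gamma$ extends to an isometric action on $\Omega$ with continuous orbit maps. Then the $k^\sep$-span of $\Omega^\Gamma$ is dense.
\end{lemma}

\begin{proof}
For $\varepsilon>0$ the quotient $\Omega_\varepsilon=\Omega/\{|x|\le\varepsilon\}$ is a $k^\sep$-vector space with a discrete semilinear action. By Galois descent it is spanned by $\Omega_\varepsilon^\Gamma$, and the transition maps between these spaces of invariants are surjective. By completeness $\Omega^\Gamma$ surjects onto each $\Omega_\varepsilon^\Gamma$.
\end{proof}

Put $\BF=\BF_q^\alg$, and let $\Lambda$ be the completed perfection of $\BF\dpl u\dpr$.

\begin{lemma}\label{LemmaTwist}
Let a profinite group $G$ act continuously on $\BF\dbl u\dbr$ by $\BF$-algebra automorphisms. Then there are a field $K$ with a section and a surjection $\Gamma\to G$ such that $\breve K^\flat\cong\Lambda$ equivariantly. In particular $K^\flat\cong\Lambda^G$.
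\end{lemma}

\begin{proof}
Let $k'$ be the rational function field over $\BF$ in variables indexed by $\coprod_UG/U$, where $U$ runs over the open normal subgroups. Then $k'$ is Galois over $k=(k')^G$ with group $G$; see \cite{Waterhouse}. Choose multiplicatively independent numbers $|u|,|\zeta|\in(0,1)$. Let $\Omega$ be the complete field of convergent series $\sum a_{ij}u^i\zeta^j$ with $i\in\BZ[\frac1p]$, $j\in\BZ$, and $a_{ij}$ in the trivially valued field $k^\sep$. Let $\Gamma$ act naturally on $k^\sep$, through $G$ on $u$, and trivially on $\zeta$. Put $K=\Omega^\Gamma$. It contains $k\dpl\zeta\dpr$ and has residue field $k$. By Lemma~\ref{LemmaDense} we have $\breve K=\Omega$.

The field $\Omega^\flat$ consists of the series with $j=0$ and coefficients in $\bigcap_m(k^\sep)^{p^m}$. The minimal polynomial over $k'$ of an element of this intersection has coefficients in $\bigcap_m(k')^{p^m}=\BF$. Hence $\Omega^\flat=\Lambda$.
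\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmCompare}]
The implications follow from $\breve K\subset\widetilde K$ and Lemma~\ref{LemmaL}(a). If $k$ is perfect, then $\widetilde K=\breve K$ and $k^\sep\subset\breve K^\flat$. Under (P) we have $(\breve K^\flat)^\Gamma=K^\flat=k$. So $\breve K^\flat=k^\sep$ by Lemma~\ref{LemmaDense}, which is (H). The next three examples prove the last assertion.
\end{proof}

\begin{example}[(U) does not imply (H)]
Let $k$ be the separable closure of a rational function field $\BF_q(a)$. Since $a\notin k^p$, the homomorphism $\BZ_p\to\varprojlim k^\times/(k^\times)^{p^m}$, $e\mapsto a^e$, is injective. As $k$ is countable, there is an $e\in\BZ_p$ such that no $a^{re}$ with $r\in\BZ_{>0}$ lies in the image of $k^\times$. Choose integers $e_m\equiv e\bmod p^m$ and put $x_m=(a^{-e_m}\zeta)^{1/p^m}$. Then $x_{m+1}^p\in k^\times x_m$. Let $K$ be the completion of $\bigcup_mk\dpl x_m\dpr$. Its residue field is $k$, so $K=\breve K$. The field $\widetilde K$ contains all $\zeta^{1/p^m}$, so (H) fails.

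Suppose $y\in K^\flat$ has $0<|y|<1$. Replacing $y$ by a power, we may assume that its leading term is $c\zeta^r$ with $c\in k^\times$ and $r\in\BZ_{>0}$. The leading term of $y^{1/p^m}\in K$ lies in $k^\times x_m^r$. Hence $c\,a^{re_m}\in(k^\times)^{p^m}$ for all $m$, contrary to the choice of $e$. So (U) holds.
\end{example}

\begin{example}[(L) does not imply (U)]
Let $G=1+p^2\BZ_p$ act by $u\mapsto(1+u)^g-1$, and take $K$ from Lemma~\ref{LemmaTwist}. Then (U) fails. Let $\gamma\in\Gamma$ map to a topological generator of $G$. The field $\Lambda$ is equivariantly the tilt of the completion of $\breve\BQ_p(\mu_{p^\infty})$; see \cite{Wintenberger}. If $x\in\Lambda^\gamma$, all $(x^{1/p^m})^\sharp$ lie in the fixed field of $G$, which is discretely valued by the Ax-Sen-Tate Theorem~\cite{Ax}. So $\Lambda^\gamma$ is trivially valued.

We claim that every finite dimensional $\gamma$-stable $E$-subspace $W'\subset\CK$ lies in $E$. Indeed, the least effective divisor bounding the poles of $W'$ is invariant under $\sigma$ and $\gamma$. By Lemma~\ref{LemmaDescent} the normalized generators of its ideal have coefficients in $\Lambda^\gamma$. So they equal $1$, which proves the claim. In particular $\CK^\gamma=E$.

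Now let $W\subset\CK$ have a basis $w_1,\dots,w_n$ with $n\ge1$, and satisfy $\gamma(W)=cW$. Then $T=c^{-1}\gamma$ is an $E$-linear automorphism of $W$. The Casorati determinant $\det(\gamma^iw_j)_{0\le i<n,\,1\le j\le n}$ is non-zero, since the $w_j$ are linearly independent over $\CK^\gamma$. Hence so is $\Delta=\det(T^iw_j)$, which differs from it by scaling the rows. We have $\gamma(\Delta)=c^n\det(T)\Delta$. Therefore the products of $n$ elements of $W$, divided by $\Delta$, span a $\gamma$-stable space. Its dimension is at least $n$, so $n=1$ by the claim. Thus (L) holds.
\end{example}

\begin{example}[(P) does not imply (L)]
Let $G$ be the group of automorphisms $u\mapsto\sum_{i\ge0}a_iu^{q^i}$ with $a_i\in\BF_{q^2}$ and $a_0=1$, and take $K$ from Lemma~\ref{LemmaTwist}. The function $f=\sum_{\nu\in\BZ}u^{q^{2\nu}}z^{-\nu}$ satisfies $f^{\sigma^2}=zf$. An element of $G$ maps it to $\sum a_if^{\sigma^i}\in E_2f+E_2f^\sigma$. So this space is $\Gamma$-stable. It has dimension two: the constant coefficient of a non-zero element of $E_2f$ has absolute value $|u|^{q^{2j}}$ with $j\in\BZ$, and that of $f^\sigma$ is $u^q$. Dividing by $f$ and applying Lemma~\ref{LemmaL}(b), we see that (L) fails.

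To prove (P) we show that $\Lambda^G=\BF$. Otherwise there is an invariant series $y=\sum_{r\in\Sigma}c_ru^r$ with all $c_r\ne0$. Here $\Sigma\subset\BZ[\frac1p]\smallsetminus\{0\}$ is non-empty and has finitely many elements below any bound. Write $r=r'\pi(r)$ with $\pi(r)\in p^\BZ$ and $r'$ an integer prime to $p$. For $m\ge1$ put
\[
\phi_m=\min_{r\in\Sigma}\bigl(r+(q^m-1)\pi(r)\bigr).
\]
The finiteness property of $\Sigma$ gives $\phi_m\to\infty$. Let $\Sigma_m$ be the finite set where the minimum is attained. The function $\pi$ is injective on it. Let $\alpha_m$ and $\beta_m$ be its least and greatest values there.

The automorphism $u\mapsto u+au^{q^m}$ changes $u^r$ by $r'a^{\pi(r)}u^{r+(q^m-1)\pi(r)}$ plus higher terms. Looking at the coefficient of $u^{\phi_m}$, we find
\[
\sum_{r\in\Sigma_m}c_rr'a^{\pi(r)}=0\qquad\text{for all }a\in\BF_{q^2}.
\]
The left side is a non-zero polynomial of degree $\beta_m/\alpha_m$ in $a^{\alpha_m}$. So $\beta_m\ge q^2\alpha_m$. Adding the inequalities which express the minimality of an element of $\Sigma_m$ and of an element of $\Sigma_{m+1}$ gives $\beta_{m+1}\le\alpha_m$. Hence $\alpha_m\le q^{2-2m}\alpha_1$, and
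\[
\phi_{m+1}\ \le\ \phi_m+(q^{m+1}-q^m)\alpha_m\ \le\ \phi_m+q^{3-m}\alpha_1.
\]
So the $\phi_m$ are bounded, a contradiction.
\end{example}

\subsection{The Tensor Square}

\begin{example}\label{ExSquare}
We show that $(\wedge^r\breve D)^{\otimes2}$ cannot be replaced by $\wedge^r\breve D$ in Theorem~\ref{ThmAll}(c). Let $q>2$, and let $K=\breve K$ be the field $\Omega$ constructed in Lemma~\ref{LemmaTwist} for trivial $G$. Let $D$ be the trivial $z$-isocrystal of rank two. Choose $\lambda\in\overline K$ with $\lambda^{q-1}=u$, and put $v=\lambda^{-1}(f_\lambda,f_{\lambda u^2})$. Then $v\in B^2$ and $v^\sigma=zu^{-1}v$. The entries of $v$ have no common zero, by \eqref{EqIndep} and Theorem~\ref{ThmCited}(f). So $v$ spans a saturated $\sigma$-line $\CL$ of degree $-1$.

Put $\Fq=t^{-2}K\dbl t\dbr v+t^2\Fp$. Then $t_H(\ulD)=t_N(\ulD)=0$, and $t_-^{-2}\CL\subset\CQ$ is saturated of degree $1$ with quotient of degree $-1$. In particular $\ulD$ is not admissible.

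Suppose that an eigenvector $x$ of $D$ had $h:=t_H(x)>t_N(x)$. Then $t_-^{-h}x$ spans a $\sigma$-line of positive degree in $\CQ$. By Theorem~\ref{ThmCited}(f) it equals $t_-^{-2}\CL$. Comparing the action of $F$ on the two generators gives $z^{-1}t^h=z^{-1}u^{-1}t^2\,w^\sigma/w$ for a unit $w$ on $Y'$. The lowest coefficients show that $u(-\zeta)^{h-2}$ is a $(q-1)$-th power in $K$. This is impossible, because the value group of $K$ is $|u|^{\BZ[1/p]}\times|\zeta|^\BZ$. So all eigenvectors of $D$ satisfy $t_H(x)\le t_N(x)$.
\end{example}

\end{document}
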